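\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{exem}{Example}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dem}{\noindent\emph{Proof} --- }
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\title{The first Dirac eigenvalue of conformal tori and integrable systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}

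\begin{document}
\maketitle

\section*{Introduction}

This article computes, for every conformal class and every spin structure on the 2-torus, the number
$$\Lambda=\inf_g\ \lambda_1(g)^2\Area(g).$$
Here $g$ runs over the conformal class and $\lambda_1$ is the first positive eigenvalue of the Dirac operator. Thus $\Lambda$ is the square of the B\"ar--Hijazi--Lott invariant, the spinorial counterpart of the Yamabe constant.

The model case is the sphere, where $\Lambda=4\pi$ (cf.\ \cite{Bar}). On any closed surface $\Lambda\le4\pi$ (cf.\ \cite{AGHM}), and Ammann \cite{Am} proved that a minimiser, possibly branched, exists when the inequality is strict. One would like to know whether it is always strict, and what $\Lambda$ is. For tori the best result we know is due to Karpukhin, M\'etras and Polterovich \cite{KMP}: the flat metric is the minimiser when its own value is less than $2\pi$. For the trivial spin structure, with modulus $\tau$ in the usual fundamental domain, this means $\im\tau>2\pi$. They conjectured that for this spin structure
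\begin{equation}\label{conj}
\Lambda=\min\Big(4\pi,\ \frac{4\pi^2}{\im\tau}\Big)\qquad\text{for all }\tau .
\end{equation}
We prove (\ref{conj}), and we show that there is no minimiser when $\im\tau<\pi$ (theorem~\ref{trivial}). So the strict inequality and the existence of a minimiser both fail on an open set of conformal classes.

For the other three spin structures the answer has a different form. Regard them as the points of order two in the torus of flat unitary line bundles, and let $x\neq0$ be any point of that torus. Inject fluid at the origin and let it spread by Hele-Shaw flow, at the rate which fills the torus in unit time. If $T(x)$ is the time at which the fluid reaches $x$, then for the Dirac operator twisted by $x$ (theorem~\ref{main})
\begin{equation}\label{formula}
\Lambda=4\pi\,T(x).
\end{equation}
In particular the flat metric is a minimiser exactly when the distance from $x$ to the origin is at most the injectivity radius. Moreover $\Lambda=4\pi$ exactly when $x$ is a minimum point of the Green function.

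Our setting resembles Khemar's description \cite{Kh} of surfaces in the octonions and the quaternions. There a conformal immersion solves a \emph{linear} equation of Dirac type, $\ast dX=-\rho\cdot dX$, and its Gauss map $\rho$ is harmonic if and only if a family of connections depending on a spectral parameter is flat. In $\im\mathbb H$ this gives the surfaces of constant mean curvature. Both halves of this description have counterparts here. The eigenvalue equation is a quaternionic linear equation of the same type, and this forces its determinant to have a fixed sign for real multipliers. A minimiser is a $\rho$-harmonic surface, and its flat connections produce further solutions of the linear equation.

Several other ingredients come from earlier work. The zero set of our determinant is Taimanov's spectral curve, whose asymptotics are known to contain the energy (cf.\ \cite{Ta}, \cite{BPP}). Minimising the energy over such curves, with curves of low genus as candidates, is the programme of Schmidt's manuscript \cite{Sc} on the Willmore functional; we use none of its results. Combining a sign condition with a summation formula is the principle of linear programming bounds such as \cite{CE}. The use of branch points to obtain solutions on a finite cover comes from \cite{Hi} and \cite{FLPP}.

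Section~1 fixes the notation. In section~2 we construct the determinant, find its sign, and show that the energy is its growth exponent. In section~3 we restrict it to a comparison curve and apply the residue theorem; a topological count shows that the residues all have the same sign. In section~4 the comparison curves are the Hele-Shaw domains, and we obtain (\ref{formula}). In section~5 they are curves of genus two, and we obtain (\ref{conj}).

\section{The Dirac equation on a torus}

\subsection{Definitions}

Let $\T=\C/\Gamma$, scaled to have area $\pi$. The length $\ell$ of a shortest non-zero vector of $\Gamma$ satisfies $\ell^2=\pi/\im\tau$. We write $\partial,\db$ for the complex derivatives and put
$$e_x(z)=\exp(x\bar z-\bar xz).$$
This function is $\Gamma$-periodic if and only if $x\in\Gamma$. So $x\mapsto e_x|_\Gamma$ identifies $\T$ with the group of unitary characters of $\Gamma$. The $e_\gamma$, $\gamma\in\Gamma$, form an orthonormal basis of $L^2(\T)$ for the normalised measure, and $\db e_\gamma=\gamma e_\gamma$, $\partial e_\gamma=-\bar\gamma e_\gamma$.

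A \emph{spinor of type} $x\in\T$ is a map $\varphi\colon\C\to\C^2$ with $\varphi(z+\gamma)=e_x(\gamma)\varphi(z)$. The four spin structures are the types with $2x=0$, and $x=0$ is the trivial one. Let $g=e^{2v}|dz|^2$. By conformal covariance, $\lambda$ is an eigenvalue of the Dirac operator of $g$ on spinors of type $x$ if and only if
\begin{equation}\label{dirac}
\db\varphi_1=q\,\varphi_2,\qquad-\partial\varphi_2=q\,\varphi_1
\end{equation}
has a non-zero solution of type $x$ for $q=\lambda e^v/2$.

A \emph{potential} is a smooth real function $q=\sum\hat q_\eta e_\eta$ on $\T$. Its \emph{energy} is
$$w=w(q)=\frac1\pi\int_\T q^2=\sum_\eta|\hat q_\eta|^2 .$$
For $q=\lambda e^v/2$ we have $\lambda^2\Area(g)=4\pi w$. Hence
$$\Lambda(x)=4\pi\inf\{w(q):\ q>0,\ (\ref{dirac})\text{ has a non-zero solution of type }x\}.$$
The flat metric gives the value $4\pi\dist(x,\Gamma)^2$ if $x\ne0$, and $4\pi\ell^2$ if $x=0$.

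The map $J(\varphi_1,\varphi_2)=(-\bar\varphi_2,\bar\varphi_1)$ is antilinear, satisfies $J^2=-1$ and preserves (\ref{dirac}). This is the quaternionic structure. It changes the type $x$ into $-x$.

\subsection{First properties}

\begin{prop}[\cite{AGHM}, \cite{Am}]\label{known}
We have $\Lambda(0)\le4\pi$. If $\Lambda(0)<4\pi$, the infimum is attained by a smooth Riemannian metric on $\T$.
\end{prop}

\begin{prop}\label{cont}
$\Lambda$ is continuous on $\T\smallsetminus\{0\}$.
\end{prop}

\dem For $x\ne0$ the operator $R_x=(\db+x)^{-1}$ maps $L^{4/3}(\T)$ into $W^{1,4/3}\subset L^4$, and it is norm continuous in $x$. We have
$$2/\lambda_1=\|e^{v/2}R_xe^{v/2}\|_{L^2\to L^2}.$$
By H\"older's inequality, $\|e^{v/2}Le^{v/2}\|_{L^2\to L^2}\le C\Area(g)^{1/2}\|L\|_{L^{4/3}\to L^4}$ for any operator $L$. So the functions $x\mapsto(\lambda_1^2\Area(g))^{-1/2}$ are locally bounded and equicontinuous, uniformly in $g$. Their supremum is therefore continuous.\fin

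We shall also need the Weierstrass functions $\wp,\zeta_W,\sigma_W$ of $\Gamma$. By Legendre's relation there is a constant $c_0$ such that $\zeta(b)=\zeta_W(b)-c_0b$ and $\sigma(b)=e^{-c_0b^2/2}\sigma_W(b)$ satisfy
\begin{equation}\label{quasi}
\zeta(b+\gamma)=\zeta(b)+\bar\gamma,\qquad\sigma(b+\gamma)=\pm e^{\bar\gamma b+|\gamma|^2/2}\sigma(b),
\end{equation}
where the sign depends only on $\gamma$. For a meromorphic function $F$ we write $F^*(a)=\overline{F(\bar a)}$.

\section{The determinant}

\subsection{Construction and sign}

For $(a,b)\in\C^2$ consider the following operator on $L^2(\T,\C^2)$:
$$D=\begin{pmatrix}b+\db&-q\\-q&a-\partial\end{pmatrix}.$$
Then $D\psi=0$ if and only if $e^{b\bar z-az}\psi$ solves (\ref{dirac}). Up to conjugation, $D$ depends only on the class of $(a,b)$ in
$$\M=\C^2/\{(\bar\gamma,\gamma):\gamma\in\Gamma\}.$$
A point is \emph{unitary} if $a=\bar b$. The kernel at $(\bar x,x)$ gives the solutions of type $x$. A point is \emph{real} if $a+\bar b\in\bar\Gamma$, which means that the multipliers $e^{b\bar\gamma-a\gamma}$ are real. The real points form four totally real planes in $\M$.

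By (\ref{quasi}) the function
$$P_0(a,b)=e^{-ab}\sigma^*(a)\sigma(b)$$
is defined on $\M$. It is real at unitary points. On each real plane it equals $\varepsilon|\sigma(b)|^2$ times a positive function, where $\varepsilon=\pm1$ depends only on the plane.

Let $D_0$ be the diagonal part of $D$. A superscript $R$ will denote compression to the span of the $e_\gamma$ with $|\gamma|\le R$. We put
\begin{equation}\label{defP}
P=P_0\,\lim_{R\to\infty}R^{2w}\,\frac{\det D^R}{\det D_0^R}.
\end{equation}

\begin{theo}\label{det}
Formula (\ref{defP}) defines a holomorphic function on $\M$, and:
\begin{description}
\item[(i)] $P$ vanishes exactly where $\ker D\ne0$, and to order at least $\dim_\C\ker D$;
\item[(ii)] $P$ is real at unitary points;
\item[(iii)] $\varepsilon P\ge0$ at real points.
\end{description}
\end{theo}

\dem Fix a point of $\C^2$, and let $E$ be the orthogonal projection onto $\ker D_0$ at that point. Nearby $D_0+E$ is invertible, and we write $D=(D_0+E)(1+K)$. Since $\sum_{\gamma\neq0}|\gamma|^{-3}<\infty$, the family $K$ is holomorphic in the Schatten class $S_3$, and $K^R\to K$ in $S_3$. In terms of the regularised determinant (cf.\ \cite{Si}),
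$$\det(1+K^R)={\det}_3(1+K^R)\,\exp\big(\tr K^R-\tfrac12\tr(K^R)^2\big).$$
For large $R$ the trace of $K^R$ does not depend on $R$. Apart from finitely many terms and factors modified by $E$,
$$\tfrac12\tr(K^R)^2=\sum_\eta|\hat q_\eta|^2\sum_{|\gamma|,\,|\gamma+\eta|\le R}\frac1{(b+\gamma)(a+\bar\gamma+\bar\eta)} .$$
When $|\gamma|$ is large compared with $1+|\eta|$, the inner term is $|\gamma|^{-2}+O((1+|\eta|)|\gamma|^{-3})$. As $\Gamma$ has covolume $\pi$, the inner sum minus $2\log R$ converges, and it is bounded by a power of $2+|\eta|$ uniformly in $R$. The $\hat q_\eta$ decay rapidly, so $\frac12\tr(K^R)^2-2w\log R$ converges locally uniformly.

The quotient $\det(D_0^R+E)/\det D_0^R$ is a fixed finite product, whose poles cancel the zeros of $P_0$ near our point. Therefore $P$ is locally ${\det}_3(1+K)$ times a holomorphic function without zeros. The same estimates show that the limit is unchanged if the disc $|\gamma|\le R$ is given another fixed centre. Hence $P$ descends to $\M$.

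Let $k=\dim\ker D$ at the chosen point. After adding an operator of rank $k$ which makes $1+K$ invertible, we see that ${\det}_3(1+K)$ is a unit times the determinant of a holomorphic $k\times k$ matrix which is zero at the point. This proves (i).

For (ii) and (iii) we may assume that $D_0$ is invertible, by continuity. Put $A=(a-\partial)^{-1}$ and $B=(b+\db)^{-1}$. With all operators compressed, the quotient in (\ref{defP}) is $\det(1-BqAq)$.

At a unitary point $A$ is the adjoint of $B$. Then $BqAq$ is a product of two Hermitian matrices, and the determinant is real.

At a real point write $a+\bar b=-\bar\gamma_0$ and centre the disc at $\gamma_0/2$. The conjugation $f\mapsto e_{\gamma_0}\bar f$ preserves the compressed space, commutes with $q$ and carries $B$ to $-A$. With respect to this conjugation and with $X=Bq$, the determinant is
$$\det(1+X\bar X)=\det\begin{pmatrix}1&-X\\\bar X&1\end{pmatrix}.$$
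This is the complex determinant of a quaternionic matrix, so it is non-negative.\fin

\subsection{Behaviour at infinity}

Fix a basis $\gamma_1,\gamma_2$ of $\Gamma$. Let $C_n$ be the boundary of the parallelogram
$$\{s_1\bar\gamma_1+s_2\bar\gamma_2:\ |s_1|,|s_2|\le n+\tfrac12\}.$$
It encloses $N=(2n+1)^2$ points of $\bar\Gamma$, and its distance to $\bar\Gamma$ is bounded below. The symbol $e^{O(1)}$ will denote the exponential of a \emph{continuous} function bounded independently of $n$. Such a factor has winding number zero.

\begin{theo}\label{asym}
For $n$ large, $a\in C_n$ and $|b|\le\ell/2$,
$$P(a,b)=\sigma^*(a)\,e^{-ab}\,|a|^{2w}\,e^{O(1)}\,\big(b-m(a,b)\big),$$
where $m$ is holomorphic in $b$ and $a\,m(a,b)\to w$ uniformly as $n\to\infty$.
\end{theo}

\dem Write $B=B'+b^{-1}\Pi$, where $\Pi$ projects onto the constants. Put $K'=B'qAq$. The square of the Hilbert--Schmidt norm of $B'qA$ is
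$$\sum_\eta|\hat q_\eta|^2\sum_{\gamma\ne0}|b+\gamma|^{-2}|a+\bar\gamma+\bar\eta|^{-2},$$
which tends to $0$ as $n\to\infty$. So $K'\to0$ in that norm. As $\Pi$ has rank one,
$$P=P_0\,\Big(1-\frac mb\Big)\,{\det}_2(1-K')\,\exp\Big(-\sum_\eta|\hat q_\eta|^2\,\theta(a+\bar\eta,b)\Big),$$
where $m=\langle qAq(1-K')^{-1}1,1\rangle$ and
$$\theta(a,b)=\lim_{R\to\infty}\Big(\sum_{0<|\gamma|\le R}\frac1{(b+\gamma)(a+\bar\gamma)}-2\log R\Big).$$

The ratio $|a|/|a+\bar\eta|$ and its inverse are $O(1+|\eta|)$. Hence the adjoint of $qAq$ sends $1$ to a vector of norm $O(1/|a|)$, and
$$m=\sum_\eta\frac{|\hat q_\eta|^2}{a+\bar\eta}+o(1/|a|)=\frac{w+o(1)}a .$$

To estimate $\theta$, compare the sum with the area integral
$$\frac1\pi\int_{|\xi|\le R}\frac{d^2\xi}{\xi(a+\bar\xi)}=2\log\frac R{|a|}\qquad(R>|a|).$$
When $\dist(a,\bar\Gamma)$ is bounded below, the error on the cell of $\gamma\neq0$ is
$$O\big(|\gamma|^{-2}|a+\bar\gamma|^{-1}+|\gamma|^{-1}|a+\bar\gamma|^{-2}\big),$$
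and the cell of $0$ contributes $O(1)$. By H\"older's inequality the sum of these errors is bounded independently of $a$. So $\theta(a,b)=-2\log|a|+O(1)$, and the exponential factor is $|a|^{2w}e^{O(1)}$. Finally $\sigma(b)/b$ and ${\det}_2(1-K')$ are of the form $e^{O(1)}$.\fin

\section{Comparison curves}

\subsection{Counting the poles}

\begin{defi}\label{curve}
A \textbf{comparison curve of weight} $t>0$ consists of a compact connected Riemann surface $S$, possibly with boundary, an interior point $o$, a holomorphic immersion $(a,b)\colon S\smallsetminus\{o\}\to\M$ which extends holomorphically across $\partial S$, and a holomorphic function $Q$ on $\M$ vanishing on the image, such that:
\begin{description}
\item[(a)] for some lift to $\C^2$ near $o$, $b$ is a local coordinate centred at $o$ and $ab\to t$;
\item[(b)] $\varepsilon Q\ge0$ at real points;
\item[(c)] $\partial_bQ=\sigma^*(a)|a|^{2t}e^{O(1)}$ on the loops $\{a\in C_n\}$ around $o$, for $n$ large;
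\item[(d)] if $\partial S\ne\varnothing$, then $Q$ is real at unitary points, and along $\partial S$ we have $a=\bar b$ and $2b\notin\Gamma$.
\end{description}
\end{defi}

On $S\smallsetminus\{o\}$ consider the meromorphic form
$$\omega=\frac{db}{\partial_aQ}=-\frac{da}{\partial_bQ}.$$
It has no zeros, and its poles are the points where $dQ=0$. Let $\ord p\ge0$ be the order of the pole at $p$.

The form $\omega$ is imaginary along $\partial S$. Indeed the real function $Q(\bar b,b)$ vanishes there, so its gradient $2\partial_aQ$ is orthogonal to $db$.

The real points of $S$ are the zeros of the map $a+\bar b\colon S\smallsetminus\{o\}\to\C/\bar\Gamma$. By (b), $dQ=0$ at such a point. So the real points are poles of $\omega$, and they are isolated. Let $\ind p$ be the local degree of $a+\bar b$ at a real point $p$, and put $\ind p=0$ at other points. Since the differential of $a+\bar b$ is never zero, $|\ind p|\le1$. Therefore
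$$\ord p-\ind p\ge0\quad\text{for every }p.$$
At a pole, equality means $\ord p=\ind p=1$. We call such a point \emph{positive}.

\begin{lem}\label{sign}
At a positive point, $\varepsilon\Res\omega>0$.
\end{lem}

\dem Let $(a',b')$ be the tangent vector in a local coordinate $s$. It is isotropic for the Hessian of $Q$. It is not in the kernel of the Hessian, because the pole is simple. So the Hessian is non-degenerate, and by (b) that of $\varepsilon Q$ is positive definite on the plane $\delta a=-\overline{\delta b}$. Thus the quadratic part of $\varepsilon Q$ is
$$c\,(b'\delta a-a'\delta b)(\bar a'\delta a-\bar b'\delta b),\qquad c>0,\quad|a'|\ne|b'| .$$
This gives $\varepsilon\omega\sim ds/\big(c(|a'|^2-|b'|^2)s\big)$. Now $|a'|^2-|b'|^2$ is the Jacobian of $a+\bar b$, and it is positive since $\ind p=1$.\fin

\begin{prop}\label{count}
Let $k$ be the number of zeros of $2b\colon S\to\T$, counted with multiplicity and including $o$. Then
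$$\sum_{p\notin\partial S,\ p\ne o}(\ord p-\ind p)+\frac12\sum_{p\in\partial S}\ord p=k+\chi(S)-2 .$$
Moreover the positive points accumulate at $o$.
\end{prop}

\dem Let $S_n$ be obtained from $S$ by removing the small disc around $o$ bounded by $\{a\in C_n\}$. Evaluate $\omega$ on the tangent of this loop, oriented as boundary of $S_n$. By (c) the result has winding number $1-N$. Since $\omega$ has no zeros and is imaginary along $\partial S$, the argument principle gives
$$\sum_{S_n\smallsetminus\partial S}\ord p+\frac12\sum_{\partial S}\ord p=\chi(S_n)-(1-N)=N+\chi(S)-2 .$$

Next write $a+\bar b=2\bar b+(a-\bar b)$. The function $a-\bar b$ is single valued and vanishes on $\partial S$. Replace it in the removed disc by any continuous extension. The resulting map $S\to\C/\bar\Gamma$ is homotopic to $2\bar b$ relative to $\partial S$, so its degree over $0$ is $-k$. On the disc this map lifts to $\C$. The boundary of the disc then winds once clockwise around each of the $N$ points enclosed by $C_n$, so the disc contributes $-N$. Hence
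$$\sum_{S_n}\ind p=N-k .$$
Subtracting gives the formula. It shows that only finitely many poles are not positive, whereas the total order of the poles in $S_n$ tends to infinity.\fin

\subsection{The residue argument}

\begin{theo}\label{residue}
Let $S$ be a comparison curve of weight $t$, and let $P$ be the determinant of a potential of energy $w\le t$. Let $\Phi$ be a meromorphic function on $S$ which is holomorphic with $\re\Phi>0$ in the interior, and imaginary on $\partial S$. Suppose that every pole of $\Phi P\omega$ in $S\smallsetminus\{o\}$ is a positive point. Then $P$ vanishes identically on $S$, and $w=t$.
\end{theo}

\dem By theorem~\ref{asym}, (a) and (c), on the loop $\{a\in C_n\}$ we have
\begin{equation}\label{decay}
P\omega=-|a|^{2(w-t)}\,e^{O(1)}\,\big(t-w+o(1)\big)\,\frac{da}a .
\end{equation}
So the integral of $\Phi P\omega$ over this loop tends to $0$, both when $w<t$ and when $w=t$. Along $\partial S$ the form $\Phi P\omega$ is real, by theorem~\ref{det}(ii). Taking real parts in the residue theorem, we find
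$$\lim_{n\to\infty}\ \sum_{p\in S_n\text{ positive}}\re\Phi(p)\ P(p)\Res_p\omega=0 .$$
By lemma~\ref{sign} and theorem~\ref{det}(iii), every term is non-negative. Hence $P$ vanishes at every positive point. Since $\varepsilon P\ge0$ on the real planes, $dP$ vanishes there too. So the positive points are zeros of $P\omega$.

The function $P\omega/da$ is now holomorphic in a punctured neighbourhood of $o$. By (\ref{decay}) and the maximum principle it is bounded, so it extends across $o$. Its zeros accumulate at $o$, so it vanishes identically. Then (\ref{decay}) gives $w=t$.\fin

\section{Non-trivial types}

\subsection{The Hele-Shaw flow}

In this subsection the variable on $\T$ is called $b$. Let $G$ be the Green function, normalised by
$$\partial\db G=1-\pi\delta_0,\qquad\min G=0 .$$
For $0\le t\le1$ let $u_t$ be the smallest non-negative lower semicontinuous function with $\partial\db u_t\le1-\pi t\,\delta_0$. Put $\Omega_t=\{u_t>0\}$. This is the weak Hele-Shaw flow with source at $0$. By the theory of the obstacle problem (cf.\ \cite{GR}), $u_t$ is of class $C^1$ away from $0$ and
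\begin{equation}\label{obst}
\partial\db u_t=\mathbf 1_{\Omega_t}-\pi t\,\delta_0 .
\end{equation}
So $\Omega_t$ has area $\pi t$. It is connected, by the maximum principle. The function $u_t$ is even, by uniqueness.

We have $u_0=0$ and $u_1=G$. Convex combinations of competitors are competitors, so $u_t$ is convex in $t$. In particular
\begin{equation}\label{mono}
u_{t'}-u_t\ge\frac{t'-t}t\,u_t\qquad(0<t<t') .
\end{equation}
Convexity gives continuity in $t$ for $t<1$, away from $b=0$. It also holds at $t=1$, since the increasing limit of the $u_t$ is a competitor for $t=1$.

\begin{defi}
The \textbf{arrival time} at $x\neq0$ is $T(x)=\max\{t\in[0,1]:u_t(x)=0\}$. We put $T(0)=0$, so that $\Omega_t=\{T<t\}$.
\end{defi}

We use the following generic regularity theorem (cf.\ \cite{Mo}, and \cite[Theorem~1.1]{FRS} for this form). \emph{Let $u_t\ge0$ be a continuous non-decreasing family of solutions of $\triangle u_t=\mathbf 1_{\{u_t>0\}}$ in a closed disc. Suppose that on each compact subset of the boundary circle where $u_t>0$ we have $u_{t'}-u_t\ge c\,(t'-t)$ for $t'>t$, with some $c>0$. Then for almost every $t$ the free boundary has only regular points.} Near a regular point, $\{u_t>0\}$ is one side of a real analytic arc.

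By (\ref{mono}) this applies to $u_t/4$ in every small disc avoiding $0$. We call $t\in(0,1)$ \emph{regular} if $\partial\Omega_t$ has only regular points and contains no point of order two.

\begin{lem}\label{dense}
The function $T$ is continuous and equals $t$ on $\partial\Omega_t$. The union of the $\partial\Omega_t$ over regular $t$ is dense in $\T$.
\end{lem}

\dem Suppose that $\partial\Omega_t$ has only regular points, and let $t'>t$. The function $u_{t'}-u_t$ is positive and superharmonic in $\Omega_t$. If $u_{t'}$ vanished at a point of $\partial\Omega_t$, this function would vanish there together with its gradient, contradicting Hopf's lemma. So $\overline{\Omega_t}\subset\Omega_{t'}$. As such times $t$ are dense, the inclusion holds for all $t<t'$.

The first assertion follows. In particular a point of order two lies on at most one $\partial\Omega_t$, so almost every $t$ is regular.

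The level sets of $T$ have area zero, since $\Omega_t$ has area $\pi t$. Thus on any disc $T$ takes a whole interval of values. If $t$ is regular and interior to this interval, the disc meets both $\Omega_t$ and its complement, so it meets $\partial\Omega_t$.\fin

\subsection{The potential associated with a domain}

Fix a regular $t$. Put $S=\overline{\Omega_t}$, $o=0$ and
$$a=\bar b-\frac{\partial u_t}{\partial b}.$$
By (\ref{obst}), $a$ is holomorphic in $\Omega_t\smallsetminus\{0\}$. Near $0$ it is odd and equals $t/b+O(b)$. On $\partial S$ it equals $\bar b$, so it extends holomorphically across this analytic curve. It is the Schwarz function of the domain (cf.\ \cite{Gu}). We obtain an immersion $(a,b)\colon S\smallsetminus\{0\}\to\M$.

The next proof is the Baker--Akhiezer construction (cf.\ \cite{Ta}), carried out on the Schottky double of $S$.

\begin{theo}\label{potential}
There is a potential $q_t>0$ of energy $t$ whose determinant $Q$ vanishes on $S$. With this $Q$, the surface $S$ is a comparison curve of weight $t$.
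\end{theo}

\dem Let $\mathbf n$ be the outward unit normal, so that $db=i\mathbf n\,ds$ on $\partial S$. For $z\in\C$ consider the pairs $(f,\tilde f)$ of holomorphic functions on $S\smallsetminus\{0\}$ such that
$$\bar f=\mathbf n\tilde f\ \text{ on }\partial S,\qquad e^{az}f\text{ and }e^{-az}\tilde f\text{ are meromorphic at }0 .$$
Such a pair satisfies
\begin{equation}\label{norm}
\int_{\partial S}|f|^2ds=\frac1i\int_{\partial S}f\tilde f\,db=2\pi\Res_0(f\tilde f\,db).
\end{equation}

\emph{The principal parts of $e^{az}f$ and $e^{-az}\tilde f$ can be prescribed, and they determine the pair.} To see this, put $f$ on $S$ and the conjugate of $\tilde f$ on the mirror image of $S$. The pairs become the sections of a line bundle $L_z$ on the double, with poles allowed at $0$ and at its mirror point. On $\partial S$ we have $f^2db=-\overline{\tilde f^2db}$, so $L_0$ is a square root of the canonical bundle. The exponential transition functions do not change the degree. Hence $L_z$ has index zero, by Riemann--Roch. By (\ref{norm}) it has no non-zero holomorphic section. So its $\db$-operator is invertible. This proves the claim, and shows that the solutions depend smoothly on $z$.

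Let $(f_1,\tilde f_1)$ be the pair with
$$e^{az}f_1=\frac1b+O(1),\qquad e^{-az}\tilde f_1=\kappa(z)+O(b).$$
By (\ref{norm}), $\kappa>0$. Since $a$ and $\mathbf n$ are odd, $(f_2,\tilde f_2)(b)=(\tilde f_1(-b),-f_1(-b))$ is another pair, with
$$e^{az}f_2=\kappa(z)+O(b),\qquad e^{-az}\tilde f_2=\frac1b+O(1).$$
Differentiating the boundary condition in $z$ shows that $(\partial_{\bar z}f_1,\partial_z\tilde f_1)$ and $(\partial_zf_2,\partial_{\bar z}\tilde f_2)$ are also pairs. Their principal parts are $(0,t\kappa/b)$ and $(-t\kappa/b,0)$. By uniqueness,
$$\partial_{\bar z}f_1=t\kappa f_2,\qquad-\partial_zf_2=t\kappa f_1 .$$
So for each $b$ the spinor $(f_1,f_2)$ solves (\ref{dirac}) with $q_t=t\kappa$.

For $\gamma\in\Gamma$ the function $M=e^{b\bar\gamma-a\gamma}$ is single valued on $S\smallsetminus\{0\}$ and has modulus one on $\partial S$. So $(Mf_j,\tilde f_j/M)$ is a pair for $z+\gamma$, with the same principal parts. Hence $f_j(z+\gamma)=Mf_j(z)$, and $\kappa$ is periodic.

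Outside a discrete set of values of $b$ the spinor $(f_1,f_2)$ is not zero. By theorem~\ref{det}(i), the determinant $Q$ of $q_t$ vanishes on $S$. In theorem~\ref{asym} we then have $b=m(a,b)$ on $S$, whence $w(q_t)=t$. Cauchy's estimate gives $\partial_bm\to0$, which yields (c). Conditions (b) and (d) follow from theorem~\ref{det} and the regularity of $t$.\fin

\subsection{Computation of the infimum}

\begin{theo}\label{main}
For every $x\in\T\smallsetminus\{0\}$, and in particular for the three non-trivial spin structures,
$$\Lambda(x)=4\pi\,T(x).$$
\end{theo}

\dem By proposition~\ref{cont} and lemma~\ref{dense}, we may assume that $x\in\partial\Omega_t$ with $t$ regular. The determinant of $q_t$ vanishes at $(\bar x,x)$, so $\Lambda(x)\le4\pi t$.

For the opposite inequality we apply proposition~\ref{count} to $S=\overline{\Omega_t}$. Here $k$ is the number of fixed points of $b\mapsto-b$ on $S$. By the Riemann--Hurwitz formula,
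$$k+\chi(S)-2=2\chi(S/\pm)-2 .$$
The left side is a sum of non-negative terms. The right side is at most $0$, because $S/\pm$ is connected and has a boundary. So both are zero. Thus every pole of $\omega$ is positive, and $S/\pm$ is a disc.

Let $\nu$ be the composition of $S\to S/\pm$ with a conformal map onto the closed unit disc, and put
$$\Phi=\frac{\nu(x)+\nu}{\nu(x)-\nu}.$$
This function has positive real part in the interior and is imaginary on $\partial S$. Its only poles are simple poles at $x$ and $-x$.

Now let $q$ be a potential of energy $w\le t$ for which (\ref{dirac}) has a non-zero solution $\varphi$ of type $x$. Then $J\varphi$ has type $-x$. So the determinant $P$ of $q$ vanishes at both poles of $\Phi$. Theorem~\ref{residue} applies and gives $w=t$.\fin

\begin{cor}\label{cases}
Let $x\ne0$.
\begin{description}
\item[(i)] $\Lambda(x)=4\pi$ if and only if $G$ attains its minimum at $x$.
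\item[(ii)] The flat metric is a minimiser if and only if $\dist(x,\Gamma)\le\ell/2$. For a spin structure this means that $x$ is half of a shortest vector of $\Gamma$.
\end{description}
\end{cor}

\dem Since $u_1=G$, we have $T(x)=1$ if and only if $G(x)=0$. This is (i).

For (ii), choose the representative $x$ nearest to $0$, so that the flat value is $4\pi|x|^2$. On the disc $\Delta_t=\{|b|^2<t\}\subset\C$ put
$$U_t=|b|^2-t-t\log(|b|^2/t).$$
If $t\le\ell^2/4$ the disc embeds in $\T$, and $u_t$ is $U_t$ extended by zero. So $T(x)=|x|^2$ when $|x|\le\ell/2$.

Now let $t=|x|^2>\ell^2/4$. We must show that $T(x)<t$, and we may assume $t\le1$. Lift $u_t$ to $\C$. The function $u_t-U_t$ is superharmonic on $\Delta_t$ and non-negative on its boundary, hence non-negative. So $u_t>0$ on $\Delta_t+\Gamma$. This set meets $\partial\Delta_t$, so $u_t-U_t$ is not identically zero. If $u_t(x)=0$, this function would vanish at $x$ together with its gradient, contradicting Hopf's lemma. So $x\in\Omega_t$.\fin

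\begin{exem}{\em
Let $\Gamma$ be rectangular, with sides $|\gamma_1|<|\gamma_2|$. The heat kernel of $\T$ is a product of heat kernels of circles, so $G$ attains its minimum only at $(\gamma_1+\gamma_2)/2$. The three spin structures therefore behave differently:
$$\Lambda\Big(\frac{\gamma_1}2\Big)=\pi|\gamma_1|^2,\qquad\Lambda\Big(\frac{\gamma_2}2\Big)<\min(4\pi,\pi|\gamma_2|^2),\qquad\Lambda\Big(\frac{\gamma_1+\gamma_2}2\Big)=4\pi .$$
The last one is antiperiodic along both sides. For it, B\"ar's inequality $\lambda_1^2\Area\ge4\pi$ holds for every metric in the conformal class. For other lattices the critical points of $G$ are studied in \cite{LW}.}
\end{exem}

\begin{rem}{\em
For $x\neq0$ we have determined the value of the infimum only. We do not classify the minimisers, nor decide whether one exists when $T(x)=1$.}
\end{rem}

\section{The trivial spin structure}

\subsection{Kernels of dimension four}

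For $x=0$ the preceding argument gives nothing, since $q=0$ already has periodic solutions. We first show that a \emph{second} quaternionic line of solutions has a definite cost. The comparison curves are now the spectral curves of the elliptic Calogero--Moser system with two particles (cf.\ \cite{Kr}).

\begin{theo}\label{four}
If the periodic solutions of (\ref{dirac}) form a space of complex dimension at least $4$, then $\int_\T q^2>2\pi$.
\end{theo}

The integral is invariant under rescaling of the lattice, so the statement holds for a flat torus of any area.\medskip

\dem Let $d\in\C$ be such that $\wp+d$ has two simple zeros. Let $S$ be the double cover $r^2=\wp(b)+d$ of $\T$. It is closed and has genus two. Put
$$a=\zeta(b)+r .$$
There are two points over $b=0$. At the first, $o$, we have $r\sim1/b$ and $ab\to2$. At the second, $o'$, the poles cancel and $a=0$. By (\ref{quasi}) we obtain an immersion $S\smallsetminus\{o\}\to\M$. Define on $\M$
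$$H=(a-\zeta(b))^2-\wp(b)-d,\qquad\tilde H(a,b)=\overline{H(-\bar b,-\bar a)},\qquad Q=P_0H\tilde H .$$
The function $H$ has simple poles along $b\in\Gamma$, and $\tilde H$ has simple poles along $a\in\bar\Gamma$. So $Q$ is holomorphic. At real points $\tilde H=\bar H$, which gives (b).

On $S$ near $o$ we have $\partial_bH\sim4/b^3$. The function $\zeta(b)-\bar b$ is periodic, so $\tilde H\sim\bar a^2$ for $a\in C_n$. Hence
$$\partial_bQ\sim e^{-2}\sigma^*(a)|a|^4 .$$
So $S$ is a comparison curve of weight $2$. Here $k=8$ and $\chi(S)=-2$, and proposition~\ref{count} gives
\begin{equation}\label{total}
\sum_p(\ord p-\ind p)=4 .
\end{equation}

We now choose $d$ so that $o'$ accounts for this whole sum. Write $\wp=b^{-2}+c_2b^2+\cdots$, so that $\zeta=b^{-1}-c_0b-\frac13c_2b^3+\cdots$. Near $o'$ we find $a=-F(b)$, where $F$ is odd and
$$F(b)=sb+s_3b^3+\cdots,\qquad s=c_0+\frac d2,\qquad s_3=\frac56c_2-\frac12(s-c_0)^2 .$$
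Put $\beta=s_3/s^2$. Its mean over the circle $|s|=1$ is $-1/2$. So on some open arc of this circle $\re\beta<0$ and $\wp+d$ has simple zeros. Take $s=e^{-2i\vartheta}$ in this arc.

In the coordinate $y$ defined by $b=e^{i\vartheta}y$,
$$a+\bar b=-e^{-i\vartheta}\big(y-\bar y+\beta y^3+O(y^5)\big).$$
The local degree of this map is the sign of $\re\beta$. So $\ind o'=-1$.

Near the origin of $\M$, the function $Q$ is a unit times $(a+F(b))(b+F^*(a))$. On $S$ the second factor equals
$$b-F^*(F(b))=-2s\,(\re\beta)\,b^3+O(b^5).$$
So $\ord o'=3$. By (\ref{total}), every other pole of $\omega$ is positive.

Suppose that $w(q)\le2$. By theorem~\ref{det}(i), $P$ vanishes to order at least $4$ at the origin, so $P\omega$ has no pole at $o'$. Theorem~\ref{residue} with $\Phi=1$ shows that $P$ vanishes on $S$. This holds for every $s$ in the arc. Thus $P$ vanishes on curves through the origin with infinitely many different tangents, and so $P\equiv0$. This contradicts theorem~\ref{asym}.\fin

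\subsection{The family of flat connections}

Suppose that $q>0$ attains $\Lambda(0)$, and let $\varphi\ne0$ be a periodic solution of (\ref{dirac}). Replace $q$ by $\lambda(q+\epsilon\eta)$, with $\eta$ smooth and real, and follow the analytic branches of eigenvalues $\lambda(\epsilon)$ through $\lambda=1$. Their derivatives are the eigenvalues of the form $-\int\eta|\varphi|^2$ relative to $\int q|\varphi|^2$ on the space of solutions.

On each branch $\lambda(\epsilon)^2\int(q+\epsilon\eta)^2$ is minimal at $\epsilon=0$. So all these derivatives equal $-\int\eta q/\int q^2$. As $\eta$ is arbitrary, after scaling $\varphi$ we obtain the Euler--Lagrange equation of \cite{Am}:
\begin{equation}\label{EL}
q=|\varphi_1|^2+|\varphi_2|^2 .
\end{equation}
It says that the surface in $\im\mathbb H$ with Weierstrass spinor $\varphi$ has constant mean curvature, that is, it is $\rho$-harmonic in the sense of \cite{Kh}. Let us write down its flat connections.

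Put $h=\bar\varphi_2\partial\varphi_1-\varphi_1\partial\bar\varphi_2$. From (\ref{dirac}) and (\ref{EL}) we get $\partial q=\bar\varphi_1\partial\varphi_1+\varphi_2\partial\bar\varphi_2$, and then $\db h=0$. So $h$ is constant. If $h$ were zero, $\bar\varphi_1/\varphi_2$ would be a holomorphic map $\T\to\C P^1$ with spherical derivative $q>0$. It would be an unramified covering, which is impossible. So $h\ne0$.

Solving for the two derivatives of $\varphi$ which do not appear in (\ref{dirac}), we find
\begin{equation}\label{other}
q\,\partial\varphi_1=(\partial q)\varphi_1+h\varphi_2,\qquad q\,\db\varphi_2=(\db q)\varphi_2-\bar h\varphi_1 .
\end{equation}
The spinor $J\varphi$ satisfies the same equations. Put
$$U=\begin{pmatrix}0&h/q\\-q&0\end{pmatrix},\qquad V=\begin{pmatrix}0&q\\-\bar h/q&0\end{pmatrix},$$
and for $\mu\in\C^*$
$$\alpha_\mu=\mu^{-1}U\,dz+\frac{\partial q\,dz-\db q\,d\bar z}{2q}\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\mu V\,d\bar z .$$
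Then $\varphi/\sqrt q$ and $J\varphi/\sqrt q$ are independent solutions of $d\psi=\alpha_1\psi$, so $d-\alpha_1$ is flat. The terms in $\mu^{\pm1}$ of the curvature vanish because $h$ is constant. Hence $d-\alpha_\mu$ is flat for every $\mu$.

We recall the finite type theorem (cf.\ \cite{PS}, \cite{BFPP}). \emph{For such a doubly periodic family with $h\ne0$, there is a non-zero Laurent polynomial $\xi_\mu$ in $\mu$, whose coefficients are smooth maps $\T\to\mathfrak{sl}_2(\C)$, such that $d\xi_\mu=[\alpha_\mu,\xi_\mu]$.}

\begin{prop}\label{cover}
If $q$ is not constant, then on some cover of $\T$ of degree at most two the periodic solutions of (\ref{dirac}) have complex dimension at least $4$.
\end{prop}

\dem For $|\mu|=1$ the form $\alpha_\mu$ is skew-Hermitian. Taking the Hermitian part of $\xi$ or of $i\xi$, we may assume that $\xi_\mu$ is Hermitian for $|\mu|=1$. If $\xi_{\mu_0}$ vanishes at one point of $\T$, it vanishes everywhere, and we divide by $\mu-\mu_0$. After finitely many divisions $\xi_\mu$ is nowhere zero for each $\mu\in\C^*$, and it is still a normal matrix for $|\mu|=1$.

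The lowest coefficient of $\xi$ commutes with $U$, so it is a multiple of $U$. In the same way the highest coefficient is a multiple of $V$. If $\xi$ were a monomial, $U$ and $V$ would be proportional. This would give $q^4=|h|^2$, and $q$ would be constant.

So $\xi$ is not a monomial. As $U$ and $V$ are invertible, the Laurent polynomial $\det\xi_\mu$, which does not depend on $z$, has at least two terms. Let $\mu\in\C^*$ be one of its zeros. Then $\xi_\mu$ is nilpotent and non-zero, so $|\mu|\ne1$.

The holonomy of $d-\alpha_\mu$ lies in $SL_2(\C)$ and commutes with $\xi_\mu$. It therefore acts by $\pm1$ on $\ker\xi_\mu$. We obtain a non-zero solution of $d\psi=\alpha_\mu\psi$ which is periodic on a cover of degree at most two.

The spinor $\varphi'=\sqrt q\,(\psi_1,\mu\psi_2)$ solves (\ref{dirac}). It also satisfies the first equation of (\ref{other}) with $h$ replaced by $\mu^{-2}h$. If $\varphi'$ were a combination of $\varphi$ and $J\varphi$, we would get $\varphi_2'=0$, and then $\varphi'=0$ by (\ref{dirac}). So the dimension is at least $3$. Because of $J$ it is even.\fin

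\subsection{Computation of the infimum}

\begin{theo}\label{trivial}
For the trivial spin structure,
$$\Lambda(0)=\min\Big(4\pi,\ \frac{4\pi^2}{\im\tau}\Big).$$
If $\im\tau\ge\pi$, the minimisers are exactly the flat metrics. If $\im\tau<\pi$, every metric in the conformal class satisfies $\lambda_1^2\Area>4\pi$, and the infimum is not attained.
\end{theo}

\dem Let $q$ be a minimiser, and suppose that it is not constant. Apply theorem~\ref{four} on the cover given by proposition~\ref{cover}. We get $2\int_\T q^2>2\pi$, that is $\Lambda(0)>4\pi$. This contradicts proposition~\ref{known}. So every minimiser is flat.

The flat value is $4\pi\ell^2=4\pi^2/\im\tau$. By proposition~\ref{known}, $\Lambda(0)$ is at most the smaller of this value and $4\pi$. If $\Lambda(0)<4\pi$, a minimiser exists, so $\Lambda(0)$ is the flat value. This proves the formula. Finally the flat metric attains $\Lambda(0)$ if and only if $\im\tau\ge\pi$, which gives the last two assertions.\fin

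\end{document}
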